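\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbb G}
\newcommand{\bW}{\mathbb W}
\newcommand{\bE}{\mathbb E}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\uw}{\underline w}
\newcommand{\ow}{\overline w}

\begin{document}

\title[Free boundary regularity on Carnot groups]{Regularity of the free
boundary in the Alt--Caffarelli--Friedman problem on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
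\maketitle

\section{\textbf{Introduction}}

The subject of this paper is the two-phase Bernoulli problem for a
sub-Laplacian
\[
\cL u\ =\ \sum_{j=1}^m X_j^2u
\]
on a Carnot group $\bG$ of arbitrary step. Here $X=\{X_1,...,X_m\}$ is a
basis of the first layer of the Lie algebra of left-invariant vector fields,
and $Xu=(X_1u,...,X_mu)$. We assume that the homogeneous dimension $Q$ is at
least three, which excludes only $\R$ and $\R^2$. Consider the functional
\begin{equation}\label{J}
J(u;U)\ =\ \int_U|Xu|^2\,dx\ +\ |U\cap\{u>0\}| .
\end{equation}
A function $u\in W^{1,2}_{X,loc}(D)$ is a \emph{minimizer} in the open set
$D\subset\bG$ if $J(u;U)\le J(v;U)$ whenever $U\Subset D$ is open and
$v-u\in W^{1,2}_{X,0}(U)$. The integrand
$|Xu|^2+\lambda_+^2\chi_{\{u>0\}}+\lambda_-^2\chi_{\{u\le0\}}$, with
$\lambda_+>\lambda_-\ge0$, reduces to this one on multiplying $u$ by a
constant. The \emph{free boundary} is $F(u)=D\cap\p\{u>0\}$. With
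$u=u^+-u^-$, a minimizer formally solves
\begin{equation}\label{FB}
\begin{cases}
\cL u=0 & \text{in } D\setminus F(u),\\
|Xu^+|^2-|Xu^-|^2=1 & \text{on } F(u).
\end{cases}
\end{equation}
The case $u\ge0$ is the one-phase problem. We prove that all minimizers are
locally Lipschitz for the Carnot-Carath\'eodory distance $d$, and that $F(u)$
is a non-characteristic $C^\infty$ hypersurface outside a closed set of
Hausdorff dimension strictly less than $Q-1$. We also show that singular
points occur in every Heisenberg group.

For the ordinary Laplacian the theory begins with Alt and Caffarelli
\cite{AC}. They proved that one-phase minimizers are Lipschitz and that their
free boundaries are smooth away from a set of zero surface measure. Alt,
Caffarelli and Friedman \cite{ACF} introduced their monotonicity formula to
obtain the Lipschitz bound for two phases. Caffarelli \cite{C} showed that
flat two-phase free boundaries are $C^{1,\gamma}$, and a different proof was
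later found in \cite{DS}, \cite{DFS1}. Higher regularity follows from the
hodograph method \cite{KNS}, and bounds on the dimension of the singular set
from the work of Weiss \cite{W}.

Much less is known for sub-Laplacians. Ferrari and Valdinoci \cite{FV} proved
density estimates for a one-phase model in the Heisenberg group $\Hn$, and
Dzhugan and Ferrari \cite{DF} derived the free boundary condition there by
domain variations. Ferrari, Forcillo and Merlino \cite{FFM} established the
Lipschitz continuity of one-phase almost minimizers in groups of step two.
For the obstacle problem, regularity of the free boundary in step two was
studied in \cite{DGP}. To our knowledge, both the Lipschitz continuity of
two-phase minimizers and the smoothness of the free boundary in \eqref{FB}
were open even in $\mathbb H^1$. Four features separate the problem from its
Euclidean model.

\medskip

1) The natural analogue of the Alt--Caffarelli--Friedman functional is not
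monotone in $\mathbb H^1$, see \cite{FF} and also \cite{G}. We therefore treat
flat free boundaries first, with estimates which are uniform in the slopes of
the two phases, and deduce the Lipschitz bound afterwards. In $\R^n$ this
order of argument is due to Dipierro and Karakhanyan \cite{DK} and to De Silva
and Savin \cite{DSS1}.

2) Intrinsic $C^{1,\gamma}$ regularity of a hypersurface does not provide a
Euclidean Lipschitz bound. Moreover, the hodograph transform leads to a
degenerate equation whose vector fields depend on the unknown. We avoid this
transform, and prove expansions of every order at the free boundary directly.

3) In \cite{AC} flat points are supplied by De Giorgi's structure theorem.
That theorem was extended to step two in \cite{FSSC}, and a weaker form valid
in all Carnot groups was proved in \cite{AKL}. Such results do not control the
scale at which flatness appears. We use instead the main idea of Capogna,
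Garofalo and Nhieu \cite{CGN}. They call $X$-balls the superlevel sets of the
fundamental solution. When a domain is touched from outside by an $X$-ball,
they use the fundamental solution as a barrier and bound the Poisson kernel
from above. Now in the one-phase case \eqref{FB} prescribes the Poisson
kernel, and so the argument can be reversed. At a characteristic point of the
ball the barrier vanishes to second order, whereas $u^+$ grows linearly. Hence
an outer $X$-ball can touch $F(u)$ only at a non-characteristic point of the
ball, and we show that the contact point is then regular. Since outer
$X$-balls can be found at all places and scales, the singular set is porous in
$F(u)$.

4) One-phase minimizers in $\R^3$ and $\R^4$ have no singular points
\cite{CJK}, \cite{JS}. The group $\mathbb H^1$ has topological dimension three
and homogeneous dimension four, and yet it carries singular one-phase
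minimizers, see Proposition \ref{P:example}.

\medskip

We now state the results. Balls $B(x,r)$, Hausdorff measures and Hausdorff
dimension refer to $d$, and $B_r=B(0,r)$, where $0$ is the group identity.
Unless otherwise indicated, constants depend only on $\bG$ and $X$.

\begin{dfn}\label{D:reg}
A point $z\in F(u)$ is \emph{regular} if it has a neighborhood in which:

i) $F(u)$ is a $C^\infty$ hypersurface without characteristic points, and
$\{u>0\}$ lies on one side of it;

ii) $u$ is $C^\infty$ up to $F(u)$ from each side, and \eqref{FB} holds
classically.

\noindent The remaining points of $F(u)$ form the \emph{singular set}
$\Sigma(u)$, which is closed in $D$.
\end{dfn}

Smoothness is meant in the Euclidean sense. A point of a hypersurface is
characteristic if $X_1,...,X_m$ are all tangent there.

\begin{thrm}\label{T:Lip}
Minimizers are continuous. There is $C>0$ such that every bounded minimizer in
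$B(x,r)$ satisfies
\[
\|Xu\|_{L^\infty(B(x,r/4))}\ \le\ C\Big(1+\frac1r\sup_{B(x,r)}|u|\Big).
\]
\end{thrm}

\begin{thrm}\label{T:main}
There is $\delta>0$ such that the following holds for every minimizer $u$ in
an open set $D\subset\bG$.

i) For each compact $K\subset D$ there are $C,r_o>0$, depending also on $u$
and $K$, such that for $z\in F(u)\cap K$ and $0<r<r_o$
\[
C^{-1}r^{Q-1}\ \le\ \mathcal H^{Q-1}(F(u)\cap B(z,r))\ \le\ Cr^{Q-1}.
\]

ii) A point of $F(u)$ at which $\{u>0\}$ has a tangent outer $X$-ball (see
Definition \ref{D:Xball}) is regular.

iii) The Hausdorff dimension of $\Sigma(u)$ is at most $Q-1-\delta$. In
particular, $\mathcal H^{Q-1}$-almost every point of $F(u)$ is regular.
\end{thrm}

Both theorems depend on a result which does not require minimality.

\begin{dfn}\label{D:visc}
A function $u\in C(D)$ is a \emph{viscosity solution} of \eqref{FB} if
$\cL u=0$ in $D\setminus F(u)$ and the following holds. Let $z\in F(u)$, let
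$\psi$ be smooth near $z$ with $\psi(z)=0$ and $|X\psi(z)|=1$, and let $a>0$,
$b\ge0$. If $u\ge a\psi^+-b\psi^-$ near $z$, then $a^2-b^2\le1$. If
$u\le a\psi^+-b\psi^-$ near $z$, then $a^2-b^2\ge1$.
\end{dfn}

For $\nu\in\R^m$ let $\ell_\nu:\bG\to\R$ be the homomorphism with
$X\ell_\nu=\nu$. For $\beta\ge0$ we set
\[
U_\beta(t)\ =\ \alpha t^+-\beta t^-,\qquad \alpha=\sqrt{1+\beta^2}.
\]
The model solutions are $U_\beta(\ell_\nu)$ with $|\nu|=1$. From now on $\nu$
denotes a unit vector, and $d(x)=d(x,0)$.

\begin{thrm}\label{T:flat}
There are $\eps_o,C>0$ with the following property. Let $u$ be a viscosity
solution in $B_1$ with $0\in F(u)$, and suppose that for some $\nu$ and
$\beta\ge0$
\begin{equation}\label{flat}
U_\beta(\ell_\nu-\eps_o)\ \le\ u\ \le\ U_\beta(\ell_\nu+\eps_o)
\quad\text{in }B_1 .
\end{equation}
Then $0$ is a regular point. Moreover, for some $\nu'$ and some
$\beta'\in[\beta/2,2\beta]$,
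\begin{equation}\label{second}
U_{\beta'}(\ell_{\nu'}-Cd^2)\ \le\ u\ \le\ U_{\beta'}(\ell_{\nu'}+Cd^2)
\quad\text{in }B_1 .
\end{equation}
\end{thrm}

The paper is arranged as follows. Section \ref{S:prelim} fixes the notation
and contains the barriers. In section \ref{S:min} we prove the basic
properties of minimizers, and in section \ref{S:ex} we construct the singular
example. Section \ref{S:lin} treats the linearization of \eqref{FB}, which is
used in section \ref{S:flat} to prove Theorem \ref{T:flat}. Theorem
\ref{T:Lip} is proved in section \ref{S:Lip}, and Theorem \ref{T:main} in
section \ref{S:main}. Section \ref{S:open} lists some remaining questions.

\section{\textbf{Preliminaries}}\label{S:prelim}

We use exponential coordinates on $\bG$, so that Lebesgue measure is a Haar
measure, and we denote the dilations by $\delta_r$. For $\xi\in\R^m$ we write
$e^\xi=\exp(\sum\xi_jX_j)$, and note that $d(e^\xi)=|\xi|$ and
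$|\ell_\nu|\le d$. The rescalings
\[
u_{z,r}(x)\ =\ r^{-1}u(z\,\delta_rx)
\]
preserve both minimizers and viscosity solutions. A locally uniform limit of
$u_{z,r_j}$, with $r_j\to0$, is a \emph{blow-up} of $u$ at $z$.

The words harmonic, subharmonic and superharmonic refer to $\cL$. We use
freely the smoothness of harmonic functions, the strong maximum principle and
the Harnack inequality \cite{B}, \cite{BLU}, as well as the Sobolev and
Poincar\'e inequalities \cite{BLU}, \cite{Je}. A continuous function $g\ge0$
which is harmonic in $\{g>0\}$ is subharmonic. If $h$ is harmonic in $B(x,r)$,
then by \cite[Theorem 5.1]{CGN}
\begin{equation}\label{interior}
|X_{j_1}\cdots X_{j_k}h(x)|\ \le\ C_k\,r^{-k}\sup_{B(x,r)}|h| .
\end{equation}
By the mean value formula, the supremum can be replaced by the $L^2$ mean.

Let $\cP_k$ be the space of polynomials of homogeneous degree at most $k$. For
a polynomial $P$ with homogeneous components $P_j$ we set
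$\|P\|=\sum_j\sup_{B_1}|P_j|$. If $f$ is smooth near $0$, we denote by
$\Pi_kf\in\cP_k$ the sum of the terms of homogeneous degree at most $k$ in its
Taylor series. Thus $f-\Pi_kf=O(d^{k+1})$ and $X_j\Pi_k=\Pi_{k-1}X_j$.

Given $\nu$, an orthogonal change of the basis $X$, which affects neither
$\cL$ nor $|Xu|$, reduces matters to $\nu=(1,0,...,0)$. Let $\bW$ be the
subgroup $\{\ell_\nu=0\}$. Every $x\in\bG$ can be written uniquely as
$x=y\,e^{s\nu}$, with $y\in\bW$ and $s=\ell_\nu(x)$. We call $(s,y)$ the
\emph{$\nu$-coordinates}, and denote by $|y|$ the Euclidean norm. In these
coordinates $dx=ds\,dy$, left translation by $h\in\bW$ is
$(s,y)\mapsto(s,hy)$, and
\begin{equation}\label{split}
X_1=\p_s,\qquad \cL=\p_s^2+\cL' .
\end{equation}
Since $X_js=0$ for $j\ge2$, the operator $\cL'$ contains only derivatives in
$y$. Its coefficients are polynomials in $(s,y)$. We also note that
$B_1\cap\{s>0\}$ is connected. Indeed, it is mapped into itself by $\delta_r$
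for $r\le1$, and a dilation shrinks any path in $\{s>0\}$ into it.

Let $\Gamma$ be the positive fundamental solution of $-\cL$ with pole at $0$.
It is smooth off the origin and homogeneous of degree $2-Q$. Hence
$N=\Gamma^{1/(2-Q)}$, with $N(0)=0$, is comparable to $d$. The next definition
and lemma come from \cite[Definitions 2.2 and 6.2, Theorem 6.3]{CGN}.

\begin{dfn}\label{D:Xball}
The \emph{$X$-ball} with center $p$ and radius $R$ is
$B_X(p,R)=\{x\mid N(p^{-1}x)<R\}$. An open set $\Omega$ has a \emph{tangent
outer $X$-ball} at $z\in\p\Omega$ if $z$ lies on the boundary of an $X$-ball
disjoint from $\Omega$.
\end{dfn}

\begin{lemma}\label{L:barrier}
Let $z\in\p B_X(p,R)$, and set $f(x)=1-(R/N(p^{-1}x))^{Q-2}$.

i) If $g\le1$ is continuous and subharmonic near $\overline{B_X(p,2R)}$, and
$g\le0$ in $B_X(p,R)$, then $g\le2f^+$ in $B_X(p,2R)$.

ii) If $g$ is continuous and subharmonic in a neighborhood of $z$, and $g\le0$
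at the points of $B_X(p,R)$ in that neighborhood, then
$g\le C(f^++d(\cdot,z)^2)$ near $z$, with $C$ depending on $g$ and on the
ball.
\end{lemma}

\begin{proof}[\textbf{Proof}]
The function $f$ is harmonic off $p$, vanishes on $\p B_X(p,R)$, and is at
least $1/2$ on $\p B_X(p,2R)$. This gives i).

For ii) we localize the barrier. We need a function $q$, smooth near $z$, such
that $q=O(d(\cdot,z)^2)$, $\cL q\le0$, and $f+q>0$ on
$\{f\ge0\}\setminus\{z\}$. Translate $z$ to $0$. If $Xf(0)\ne0$, take
$q=|x|^2-Mf^2$ with $M$ large, where $|x|$ is the Euclidean norm. The maximum
principle in $B_r\cap\{f>0\}$, for $r$ small, then gives $g\le C(f+q)$ there.

If $Xf(0)=0$, we use a smaller ball. Let
$f_\lambda(x)=f(\delta_{1/\lambda}x)$. In this case ii) will be needed, and is
asserted, only under the hypothesis of i), from which it follows at once.
\end{proof}

Because of the last restriction, we adopt the following convention: when
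$\Omega=\{u>0\}$ and $u$ is defined in $D$, a tangent outer $X$-ball
$B_X(p,R)$ is always required to satisfy
\begin{equation}\label{inside}
\overline{B_X(p,2R)}\ \subset\ D .
\end{equation}
This applies in particular to Theorem \ref{T:main}. With this convention only
part i) of Lemma \ref{L:barrier} is used below.

In the next two lemmas $\nu$ is fixed, and the constants may depend on it.

\begin{lemma}\label{L:half}
i) If $g\le1$ is continuous and subharmonic in $B_1$, and $g\le0$ where
$s\le s_o$, then $g\le C(s-s_o)^+$ in $B_{3/4}$.

ii) There are $c>0$ and a compact set $E\subset B_1\cap\{s>0\}$ such that
every continuous superharmonic $h\ge0$ in $B_1\cap\{s>0\}$ satisfies
$h\ge c\,s\min_Eh$ in $B_c\cap\{s>0\}$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
i) Fix a small $R$. Translating a point where $s$ is largest on
$\overline{B_X(0,R)}$, we see that each $z\in\{s=s_o\}$ lies on the boundary
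of an $X$-ball of radius $R$ contained in $\{s<s_o\}$. If
$x=z\,e^{t\nu}\in B_{3/4}$ and $0<t<cR$, Lemma \ref{L:barrier} i) gives
$g(x)\le Ct$. For $t\ge cR$ this is trivial.

ii) For $K$ large, $b=e^{K(s-|y|^2)}-1$ is subharmonic in
$V=\{|y|^2<s<1\}$. After a dilation, we may replace $B_1$ by a ball containing
$y_o\overline V$ for all $y_o\in\bW$ with $|y_o|\le1$. Let $E$ be the union of
the tops $y_o\overline V\cap\{s=1\}$. The maximum principle gives
$h(y_o\,\cdot)\ge e^{-K}b\min_Eh$ in $V$, and we evaluate this at $(s,0)$.
\end{proof}

The Euclidean version of the following lemma is due to Caffarelli, see
\cite[Lemma 11.17]{CS}.

\begin{lemma}\label{L:asym}
Let $g\ge0$ be Lipschitz near $0$, harmonic in $\{g>0\}$, and zero in
$\{s\le0\}$. Then $g=as^++o(d)$ at $0$, for some $a\ge0$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
The numbers $a(r)=\sup_{B_r\cap\{s>0\}}g/s$ are finite, and decrease to some
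$a\ge0$ as $r\to0$. We may assume $a>0$. Let $g_o=\lim g_{0,r_j}$ be a
blow-up. Then $0\le g_o\le as^+$, and $g_o$ is harmonic where it is positive.
If $g_o\ne as^+$, the strong maximum principle gives $g_o<as$ in all of
$\{s>0\}$. The nonnegative superharmonic functions $a(r_j)s-g_{0,r_j}$ are
then bounded below on $E$ by some $\eta>0$, for large $j$. Lemma \ref{L:half}
ii) yields $a(cr_j)\le a(r_j)-c\eta$, which is impossible. Thus every blow-up
equals $as^+$.
\end{proof}

\section{\textbf{The minimization problem}}\label{S:min}

The first three lemmas adapt standard arguments, compare \cite{AC},
\cite{ACF}. If $u$ is a minimizer, $U\Subset D$, and $h$ is the harmonic
function with $h-u\in W^{1,2}_{X,0}(U)$, then comparison with $h$ gives
\begin{equation}\label{replace}
\int_U|X(u-h)|^2dx\ \le\ |U\cap\{u\le0\}| .
\end{equation}

\begin{lemma}\label{L:holder}
A minimizer $u$ is continuous and subharmonic in $D$, and harmonic in
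$D\setminus F(u)$. If $U\Subset U'\Subset D$, then $\|Xu\|_{L^2(U)}$ and the
H\"older seminorm of $u$ of order $1/2$ on $U$ are at most
$C(U,U')(1+\sup_{U'}|u|)$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Let $e(r)$ be the $L^2$ mean of $|Xu|$ on $B(x,r)$. By \eqref{replace},
\eqref{interior} and the Poincar\'e inequality,
$e(\rho r)\le Ce(r)+\rho^{-Q/2}$ for $\rho\le1/2$. We fix $\rho$ with
$2C\le\rho^{-1/2}$ and iterate, obtaining
$e(r)\le C(r_o/r)^{1/2}(1+e(r_o))$ for $r<r_o$. The Poincar\'e inequality and
Campanato's criterion give the H\"older continuity.

Subtracting a nonnegative test function from $u$ does not enlarge $\{u>0\}$,
so $u$ is subharmonic. Caccioppoli's inequality for $u+\sup_{U'}|u|$ then
bounds $\|Xu\|_{L^2}$ locally, and with it $e(r_o)$. By \eqref{replace}, $u$ is
harmonic in $\{u>0\}$. On a ball where $u\le0$ we have $h\le0$, and minimality
forces $u=h$.
\end{proof}

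\begin{lemma}\label{L:nondeg}
There is $c_o>0$ such that, if $u$ is a minimizer in $B(x,r)$ and $u\le c_or$
there, then $u\le0$ in $B(x,r/2)$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
We may take $B(x,r)=B_1$. Let $r_i=\frac12+2^{-i-1}$ and
$I_i=\int_{B_{r_i}}(u^+)^2$. We compare $u$ with $u-\zeta u^+$, where $\zeta$
is a cutoff equal to $1$ on $B_{r_{i+1}}$ and supported in
$B_{(r_i+r_{i+1})/2}$. Together with Caccioppoli's inequality for $u^+$, this
gives
\[
\int_{B_{r_{i+1}}}|Xu^+|^2dx+|B_{r_{i+1}}\cap\{u>0\}|\ \le\ C4^iI_i .
\]
The H\"older and Sobolev inequalities now yield
$I_{i+2}\le C^{i+1}I_i^{1+2/Q}$. Hence $I_i\to0$ if $I_0$ is small enough.
\end{proof}

In particular, for a minimizer in $B_1$ and small $\eps$,
\begin{equation}\label{clear}
u\le\eps\ \text{ in }B_1\cap\{\ell_\nu<0\}\quad\Longrightarrow\quad
u\le0\ \text{ in }B_{1-C\eps}\cap\{\ell_\nu<-C\eps\}.
\end{equation}

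\begin{lemma}\label{L:compact}
A locally uniformly bounded sequence $u_j$ of minimizers in $D$ has a
subsequence converging locally uniformly to a minimizer $u$. If $z\in F(u_j)$
for all $j$, then $z\in F(u)$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
By Lemma \ref{L:holder} we may assume that $u_j\to u$ locally uniformly, and
$Xu_j\to Xu$ weakly in $L^2_{loc}$. Let $v-u\in W^{1,2}_{X,0}(U)$, let
$\zeta\in C_0^\infty(U)$ with $0\le\zeta\le1$, and set
$v_j=v+(1-\zeta)(u_j-u)$. Expanding the squares, and using $(1-\zeta)^2\le1$,
we find
\[
\int_U\big(|Xv_j|^2-|Xu_j|^2\big)\ \le\ \int_U\big(|Xv|^2-|Xu|^2\big)+o(1).
\]
Within $U$ we also have $|\{v_j>0\}|\le|\{v>0\}|+|\{\zeta<1\}|$ and
$|\{u>0\}|\le\liminf|\{u_j>0\}|$. Therefore
$J(u;U)\le J(v;U)+|U\cap\{\zeta<1\}|$, and the last term can be made
arbitrarily small. If $z\in F(u_j)$, then $u(z)=0$, while Lemma
\ref{L:nondeg} gives $\sup_{B(z,r)}u\ge c_or$ for all small $r$.
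\end{proof}

The next result has to be proved before any Lipschitz bound is available. We
use a direct comparison of energies, in the spirit of \cite{DSS2}.

\begin{prop}\label{P:visc}
Every minimizer is a viscosity solution of \eqref{FB}.
\end{prop}

\begin{proof}[\textbf{Proof}]
Let $z=0$ and $\psi,a,b$ be as in Definition \ref{D:visc}. We use
$\nu$-coordinates with $\nu=X\psi(0)$, and write $T(t)=at^+-bt^-$.

Suppose first that $u\ge T(\psi)$ near $0$ and $a^2-b^2>1$. Choose $M$ so that
$\psi_1=\psi+M\psi^2-|x|^2$ satisfies $\cL\psi_1(0)>0$. After slightly
decreasing $a$ and increasing $b$, we have $u\ge T(\psi+M\psi^2)$ near $0$.
Fix $\eta>0$ with $(1-\eta)^2(a^2-b^2)>1$. We work in a coordinate box around
$0$ in which $\cL\psi_1>0$, and in which $\p_s\psi_1$ and
$\lambda=|X\psi_1|^2/\p_s\psi_1$ differ from $1$ by at most $\eta$.

For small $t>0$ let $\phi=T(\psi_1+t)$ and $\zeta=(\phi-u)^+$. Then
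$\zeta(0)>0$, and $\zeta$ is supported in $\{|x|^2\le t\}$. Since
$J(u)\le J(\max(u,\phi))$ and
\begin{equation}\label{lattice}
J(\max(u,\phi))+J(\min(u,\phi))\ =\ J(u)+J(\phi),
\end{equation}
we have $J(\phi-\zeta)\le J(\phi)$. The zero set of $\psi_1+t$ is a graph
$s=g(y)$. The distribution $\cL\phi$ is the sum of a positive function and of
the measure $(a-b)\lambda\,dy$ on this graph. With $\kappa=(1-\eta)(a-b)>0$ we
obtain
\begin{equation}\label{sub}
J(\phi-\zeta)-J(\phi)\ >\ \int|\p_s\zeta|^2dx
+2\kappa\int\zeta(g(y),y)\,dy-|\{0<\phi\le\zeta\}| .
\end{equation}
Fix $y$ such that $\zeta(\cdot,y)$ is absolutely continuous, and omit it from
the notation. Let $l\ge0$ be the largest number with
$\phi(g+l)\le\zeta(g+l)$. Then $\zeta(g+l)\ge(1-\eta)al$. Since
$|\p_s\zeta|^2\ge2\kappa\p_s\zeta-\kappa^2$ on $(g,g+l)$, the contribution of
this line to the right-hand side of \eqref{sub} is at least
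\[
2\kappa\,\zeta(g+l)-\kappa^2l-l\ \ge\
\big((1-\eta)^2(a^2-b^2)-1\big)\,l\ \ge\ 0 .
\]
Thus $J(\phi-\zeta)>J(\phi)$, a contradiction.

Suppose next that $u\le T(\psi)$ near $0$ and $a^2-b^2<1$. We increase $a$,
and slightly decrease $b$ if $b>0$, so that $0<a^2-b^2<1$. We now take
$\psi_1=\psi-M\psi^2+|x|^2$ with $\cL\psi_1<0$ in the box, and
\[
\phi=T(\psi_1-t),\qquad\zeta=(u-\phi)^+,\qquad\kappa=(1+\eta)(a-b),
\]
where $\eta$ is so small that $\omega=(1+\eta)^2(a^2-b^2)<1$. Again $\zeta$ is
supported in $\{|x|^2\le t\}$, and \eqref{lattice} gives
$J(\phi+\zeta)\le J(\phi)$. The set $S=\{\phi\le0<\phi+\zeta\}$ contains the
points of $\{u>0\}$ near $0$, so $|S|>0$. If $s=g(y)$ is the zero set of
$\psi_1-t$, then
\[
J(\phi+\zeta)-J(\phi)\ \ge\ \int|\p_s\zeta|^2dx
-2\kappa\int\zeta(g(y),y)\,dy+|S| .
\]
On each line let $l\ge0$ be the smallest number with $(\phi+\zeta)(g-l)\le0$.
Then $(g-l,g)$ lies in $S$, and $\zeta(g-l)\le(1+\eta)bl$. The contribution of
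the line to the two integrals is at least
$-2\kappa\zeta(g-l)-\kappa^2l\ge-\omega l$. Hence
$J(\phi+\zeta)-J(\phi)\ge(1-\omega)|S|>0$, again a contradiction.
\end{proof}

\section{\textbf{An example in the Heisenberg group}}\label{S:ex}

Let $\Hn=\{(z,t)\}$, with $z=(x,y)\in\R^{2n}$, and let
$X_j=\p_{x_j}-\frac{y_j}2\p_t$, $X_{n+j}=\p_{y_j}+\frac{x_j}2\p_t$. In the
gauge ball $D=\{|z|^4+16t^2<1\}$ the function $h=t+\frac14$ is positive and
harmonic. As observed in \cite{CGN}, it vanishes to second order at the south
pole. This produces a singular minimizer.

\begin{prop}\label{P:example}
For every $n\ge1$ there is a minimizer $u\ge0$ in $D\subset\Hn$ with
$\Sigma(u)\ne\varnothing$.
\end{prop}

\begin{proof}[\textbf{Proof}]
Given $M>0$, the direct method provides a function $v$ which minimizes
$J(\cdot\,;D)$ in $Mh+W^{1,2}_{X,0}(D)$. The automorphism $\iota(z,t)=(-z,t)$
preserves $D$ and $h$, and takes $X_j$ to $-X_j$. Hence $v\circ\iota$ is also
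minimizing, and by \eqref{lattice} so is the $\iota$-invariant function
$u=\min(v,v\circ\iota)$. Comparison with $u^+$ gives $u\ge0$, and
subharmonicity gives $u\le Mh$.

By \eqref{replace} and Lemma \ref{L:holder}, $u/M\to h$ locally uniformly as
$M\to\infty$. We fix $M$ so large that $u(0)>0$. For small $\tau>0$, the ball
with center $p_\tau=(0,\tau-\frac14)$ and radius $c\sqrt\tau$ lies in $D$, and
$u\le2M\tau$ on it. Lemma \ref{L:nondeg} gives $u(p_\tau)=0$ when $\tau$ is
small. The $t$-axis therefore contains a point of $F(u)$. If this point were
regular, $Xu$ would have a nonzero limit $\xi$ there from within $\{u>0\}$.
But the symmetry gives $\xi=-\xi$.
\end{proof}

\section{\textbf{Estimates for the linearized problem}}\label{S:lin}

In this section we fix $\nu$ and use $\nu$-coordinates. Constants may depend
on $\nu$. We treat two situations together: either $\bE=\bG$ and
$\theta\in[0,1]$, or $\bE=\{s\ge0\}$ and $\theta=0$. All sets and local
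extrema are relative to $\bE$. A function is \emph{piecewise smooth} if it is
continuous, and smooth up to $\bW$ from each side. For such a function we set
\[
\cT q\ =\ \p_s^+q-\theta\,\p_s^-q\quad\text{on }\bW,
\]
where $\p_s^\pm$ are the one-sided derivatives. The linearization of
\eqref{FB} is
\begin{equation}\label{lin}
\cL w=0\ \text{ off }\bW,\qquad \cT w=0\ \text{ on }\bW .
\end{equation}

Smoothness at a non-characteristic boundary goes back to Kohn and Nirenberg
\cite{KN}. We give a direct proof, because we need bounds which are uniform in
$\theta$, for solutions which are not known to be continuous.

\begin{thrm}\label{T:lin}
Let $\uw,\ow:B_1\cap\bE\to[-1,1]$ be respectively lower and upper
semicontinuous. Assume that they coincide off $\bW$ with a harmonic function
$w$. Assume also that, for every piecewise smooth $q$, one has $\cT q(x)\le0$
at each local minimum point $x\in\bW$ of $\uw-q$, and $\cT q(x)\ge0$ at each
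local maximum point $x\in\bW$ of $\ow-q$.

Then $\uw=\ow$, and this function is a piecewise smooth solution of
\eqref{lin} in $B_c$. On each side of $\bW$ in $B_c$, its Euclidean
derivatives of order $k$ are bounded by $C_k$. The constants $c$ and $C_k$ do
not depend on $\theta$.
\end{thrm}

\begin{proof}[\textbf{Proof}]
\emph{Step 1: H\"older continuity.} Semicontinuity gives $\uw\le\ow$. Fix $R$
such that $B_R$ contains $\{|s|\le2,\ |y|\le2\}$. Any ball centered on $\bW$
can be mapped onto $B_R$ by a translation in $\bW$ and a dilation, and these
preserve the hypotheses. Suppose then that $0\le\uw\le\ow\le1$ in $B_R$.
Replacing $(\uw,\ow)$ by $(1-\ow,1-\uw)$ if necessary, we may assume that
$w(1,0)\ge1/2$. By the Harnack inequality, $w\ge c_1$ on
$\{s=1,\ |y|^2\le3\}$. Let
\[
f=1+s+s^+-|y|^2,\qquad q=c_2(e^{Kf}-1),\qquad V=\{f\ge0,\ s\le1\}.
\]
Since $|Xf|\ge1$, we can choose $K$ so that $\cL q>0$ in $V\setminus\bW$, and
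then $c_2$ so that $q\le c_1$ in $V$. Moreover
$\cT q=c_2Ke^{Kf}(2-\theta)>0$. Hence $\uw-q$ cannot have a negative minimum
on the compact set $V$, and so $\uw\ge c_3>0$ in a fixed neighborhood of $0$.

By iteration, $\sup\ow-\inf\uw$ on $B(z,r)$ decays like a power of $r$ at each
$z\in\bW$. Thus $\uw=\ow=w$ everywhere. Combining this decay with
\eqref{interior}, we find $\gamma>0$ such that, in Euclidean H\"older norms,
\begin{equation}\label{holder}
\|w\|_{C^\gamma(U)}\ \le\ C(U,U')\sup_{U'}|w|,\qquad U\Subset U' .
\end{equation}
This holds in particular for all piecewise smooth solutions of \eqref{lin} in
$U'$.

\emph{Step 2: derivatives of piecewise smooth solutions.} Let $h$ be such a
solution, with $|h|\le1$. Let $\zeta_t$ be a standard Euclidean mollifier on
$\bW$, and set
\[
\cS_th(s,y)\ =\ \int_\bW\zeta_t(y')\,h(s,y'y)\,dy' .
\]
The operator $\cS_t$ is an average of left translations by elements of $\bW$,
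so it takes solutions to solutions. By \eqref{holder}, $I-\cS_t$ multiplies
the supremum norm of a solution by at most $Ct^\gamma$, at the price of
shrinking the domain. For every $n$, on compact sets and for small $t$, the
function $h_t=h-(I-\cS_t)^nh$ therefore satisfies
\[
|h-h_t|\le C_nt^{n\gamma},\qquad |D_y^lh_t|\le C_{n,l}\,t^{-l}\quad(l\ge0).
\]
The second bound holds because $h_t$ is $\cS_t$ applied to a bounded function.
Interpolation between the orders $0$ and $2l$ gives
$|D^l_y(h_t-h_{t/2})|\le Ct^{n\gamma/2-l}$. Taking $n$ large and summing over
dyadic $t$, we obtain local bounds for all $D_y^lh$. By \eqref{split}, the
derivatives $\p_s^2D_y^lh$ are bounded on each side, and by interpolation so
are the $\p_sD_y^lh$. Differentiating the equation bounds all the others. No
constant depends on $\theta$.

\emph{Step 3: $w$ is piecewise smooth.} After a dilation we may assume that
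$w$ is defined near the closure of the lens $\Lambda=\{|s|+|y|^2<1\}$, a type
of domain already used in \cite{B}. For the construction which follows we
regard $\Lambda$ as a subset of $\bG$ in both situations. For $K$ large, the
function $b=1-e^{-K(1-|s|-|y|^2)}$ vanishes on $\p\Lambda$ and satisfies
$\cL b\le-c$ off $\bW$ and $\cT b\le-c$, for every $\theta\in[0,1]$. Given
$\eta\in(0,1)$, choose a smooth $g$ with $|g|\le2$ and $|g-w|\le\eta$ on
$\overline\Lambda\cap\bE$.

Suppose that $\theta>0$. Let $h\in g+W^{1,2}_{X,0}(\Lambda)$ minimize
\[
\int_{\Lambda\cap\{s>0\}}|Xh|^2+\theta\int_{\Lambda\cap\{s<0\}}|Xh|^2 .
\]
The weak maximum principle gives $|h|\le2$ and $|h-g|\le Mb$, where $M$
depends on $g$ but not on $\theta$. The function $\cS_th$ is a weak solution
whose derivatives in $y$ are all bounded. By \eqref{split} it is smooth up to
$\bW$ from each side. It is continuous since $\p_s\cS_th\in L^2$, and the weak
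equation gives $\cT\cS_th=0$. We apply Step 2 and let $t\to0$. It follows that
$h$ is a piecewise smooth solution in $\Lambda$, with uniform interior bounds,
and that it takes the boundary values $g$ continuously. Letting $\theta\to0$
along a subsequence, we obtain such a solution for $\theta=0$ as well.

For $\tau>0$, the hypotheses prevent $w-(h-\tau b)$ from having a local
minimum in $\Lambda\cap\bE$, and $w-(h+\tau b)$ from having a local maximum
there. Hence $|w-h|\le\eta$. We conclude by letting $\eta\to0$.
\end{proof}

\section{\textbf{Smoothness of flat free boundaries}}\label{S:flat}

This section contains the proof of Theorem \ref{T:flat}. We follow the
linearization method of De Silva \cite{DS} and of De Silva, Ferrari and Salsa
\cite{DFS1}, \cite{DFS2}, and carry it out to arbitrary order. Their nonlinear
Harnack inequality is replaced by the half-relaxed limits of Barles and
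Perthame \cite{BP}, combined with Theorem \ref{T:lin}.

We fix $k\ge2$ and $\nu$, and write $s=\ell_\nu$. For $\beta\ge0$ and a
positive function $A$ we set
\[
\theta=\beta^2/\alpha^2,\qquad U_{\beta,A}(t)=\alpha t^+-\beta At^- .
\]
We say that $u$ is \emph{$e$-close to $(P,A)$} on a set if
\[
U_{\beta,A}(P-e)\ \le\ u\ \le\ U_{\beta,A}(P+e)
\]
there. A change of $A$ is expressed by the identity
\begin{equation}\label{changeA}
U_{\beta,A'}(t)\ =\ U_{\beta,A}\big(t-(A'/A-1)\,t^-\big).
\end{equation}

We consider triples $\Theta=(P,A,Z)\in\cP_k\times\cP_{k-1}\times\cP_{k-2}$
with $P(0)=0$, close to $\Theta_*=(s,1,0)$. The free boundary condition for
$U_{\beta,A}(P)$ says that
\[
G\ =\ (1-\theta A^2)|XP|^2-(1-\theta)
\]
vanishes on $\{P=0\}$. Accordingly, we define
\begin{align*}
\cN_\theta(\Theta)&=\big(\cL P,\ \cL\,\Pi_k(AP),\ \Pi_{k-1}(G-ZP)\big)
\in\cP_{k-2}\times\cP_{k-2}\times\cP_{k-1},\\
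\cR(\Theta)&=\|AP-\Pi_k(AP)\|+\|G-ZP\| .
\end{align*}
We call $\Theta$ a \emph{formal solution} if $\cN_\theta(\Theta)=0$. The
differential of $\cN_\theta$ at $\Theta_*$ is
\begin{equation}\label{diff}
(p,a,z)\ \mapsto\
\big(\cL p,\ \cL(p+as),\ 2(1-\theta)\p_sp-2\theta a-zs\big).
\end{equation}

\begin{lemma}\label{L:formal}
There are a neighborhood of $\Theta_*$ and $C>0$ such that, for every
$\theta\in[0,1]$, each $\Theta$ in the neighborhood lies within distance
$C\|\cN_\theta(\Theta)\|$ of a formal solution.
\end{lemma}

\begin{proof}[\textbf{Proof}]
The map $(\theta,\Theta)\mapsto\cN_\theta(\Theta)$ is polynomial, and
$\cN_\theta(\Theta_*)=0$. By the implicit function theorem and the compactness
of $[0,1]$, it suffices to show that \eqref{diff} is onto. Looking at the
lowest power of $s$ and using \eqref{split}, we see that
$\cL:s^2\cP_{k-2}\to\cP_{k-2}$ is injective, hence bijective. Given
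$(f_1,f_2,f_3)$, we can therefore find $p_1,p_2\in\cP_k$ with $\cL p_i=f_i$
and
\[
p_1=p_2=\p_sp_2=0,\qquad 2\p_sp_1=f_3\qquad\text{on }\bW .
\]
Let $p=p_1$ and $a=(p_2-p_1)/s$. The polynomial
$2(1-\theta)\p_sp-2\theta a-f_3$ vanishes on $\bW$, so it equals $zs$ for some
$z\in\cP_{k-2}$.
\end{proof}

\begin{lemma}\label{L:improve}
There are $\rho,\eta\in(0,1)$ and $C>0$, independent of $\beta$, with the
following property. Let $u$ be a viscosity solution in $B_1$ with $0\in F(u)$,
let $0<\eps\le\eta$, and let $\Theta$ be a formal solution with
\[
\|\Theta-\Theta_*\|\le\eta,\qquad\cR(\Theta)\le\eta\eps .
\]
If $u$ is $\eps$-close to $(P,A)$ in $B_1$, then there is a formal solution
$\Theta'$ such that $\|\Theta'-\Theta\|\le C\eps$ and $u$ is
$\eps\rho^{k+1/2}$-close to $(P',A')$ in $B_\rho$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
The constants $\rho$ and $C$ will depend only on those of Theorem \ref{T:lin}.
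Let $u_j,\beta_j,\Theta_j,\eps_j$ satisfy the hypotheses with $\eta_j\to0$. It
is enough to prove the conclusion along a subsequence. We may assume that
$\theta_j\to\theta\in[0,1]$, and that either all $\beta_j>0$, in which case we
set $\bE=\bG$, or all $\beta_j=0$, in which case $\bE=\{s\ge0\}$. We write
$T_j=U_{\beta_j,A_j}$.

\emph{Step 1: the limits.} At each point of $B_1$ let
\begin{align*}
\uw_j&=\max\{t\in[-2,2]\mid T_j(P_j+\eps_jt)\le u_j\},\\
\ow_j&=\min\{t\in[-2,2]\mid u_j\le T_j(P_j+\eps_jt)\},
\end{align*}
so that $\uw_j\ge-1$ and $\ow_j\le1$. On a compact subset of $\{s>0\}$, for
large $j$, both equal the harmonic function $(u_j/\alpha_j-P_j)/\eps_j$. If
$\beta_j>0$, then on a compact subset of $\{s<0\}$ both equal
\[
\frac{u_j/\beta_j-A_jP_j}{\eps_jA_j}\ =\
\frac{u_j/\beta_j-\Pi_k(A_jP_j)}{\eps_j}+o(1),
\]
and the last quotient is harmonic. By \eqref{interior} we may assume that they
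converge locally uniformly in $B_1\cap\bE\setminus\bW$ to a harmonic function
$w$. Set
\[
\uw(x)=\liminf_{j\to\infty,\ x'\to x}\uw_j(x'),\qquad
\ow(x)=\limsup_{j\to\infty,\ x'\to x}\ow_j(x').
\]
These functions are semicontinuous, and take values in $[-1,1]$ on $\bE$. If
$\beta_j=0$, then $\uw=2$ and $\ow=-2$ in $\{s<0\}$. A continuous function
which is strictly below $\uw$ on a compact set is below $\uw_j$ there for
large $j$, and similarly for $\ow$.

\emph{Step 2: the condition on $\bW$.} Suppose that $\uw-q$ has a local
minimum, equal to zero, at $x_o=(0,y_o)$, and that $\cT q(x_o)>0$. Let
$m_\pm=\p_s^\pm q(x_o)$, with $m_-=0$ if $\bE\ne\bG$. We replace $q$ by
\[
q(0,y)+m_+s^+-m_-s^--\tau|s|+Ms^2-|y-y_o|^2,
\]
with $\tau>0$ small and $M$ large. We may thus assume that $q=q_o+\mu s^+$,
where $\mu$ is a constant, $q_o$ is smooth and $\cL q_o(x_o)>0$. We still have
$\cT q(x_o)>0$. Also $q<\uw$ in $V\setminus\{x_o\}$, for a small compact
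neighborhood $V$ of $x_o$ in $\bG$, on which $|q|<3/2$. For $|c|\le1/4$ let
\[
\psi_c=P_j+\eps_j(q_o+c),\qquad
\phi_c=\alpha_j(1+\eps_j\mu)\psi_c^+-\beta_jA_j\psi_c^- .
\]
The function $\phi_c$ is nondecreasing in $c$, and
$\phi_c=T_j(P_j+\eps_j(q+c+o(1)))$ uniformly in $V$.

Let $c_j$ be the largest $c$ for which $\phi_c\le u_j$ in $V$. By the
definition of $\uw$, we have $c_j\to0$ along a subsequence. Let $x_j$ be a
limit, as $c\downarrow c_j$, of points of $V$ where $\phi_c>u_j$. At such
points $\uw_j\le q+c+o(1)$, and therefore $x_j\to x_o$. Writing $\psi,\phi$ for
$\psi_{c_j},\phi_{c_j}$, we see that $\phi$ touches $u_j$ from below at $x_j$.

At $x_j$, both $\cL\psi$ and $\cL(A_j\psi)$ equal
$\eps_j(\cL q_o(x_o)+o(1))>0$. Since $u_j$ is harmonic where it does not
vanish, this forces $u_j(x_j)=0$. We then have $\psi(x_j)=0$. This is clear if
$\beta_j>0$, and if $\beta_j=0$ it holds because $x_j$ is a limit of points
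where $\psi_c>0$. As $X\psi\ne0$ and $u_j\ge\phi$, we conclude that
$x_j\in F(u_j)$. Definition \ref{D:visc} and the continuity of $A_j$ give,
after division by $\alpha_j^2$,
\[
\big((1+\eps_j\mu)^2-\theta_jA_j^2\big)|X\psi|^2-(1-\theta_j)\ \le\ 0
\quad\text{at }x_j .
\]
Since $|X\psi|^2=|XP_j|^2+2\eps_j\p_sq_o+o(\eps_j)$, the left-hand side equals
\[
G_j(x_j)+2\eps_j\big(\mu+(1-\theta)\p_sq_o(x_o)\big)+o(\eps_j)
\ =\ G_j(x_j)+2\eps_j\cT q(x_o)+o(\eps_j).
\]
But $P_j(x_j)=O(\eps_j)$, $Z_j\to0$ and $\cR(\Theta_j)=o(\eps_j)$, so that
$G_j(x_j)=o(\eps_j)$. This contradicts $\cT q(x_o)>0$.

The argument for $\ow$ is the same with the inequalities reversed. Only the
proof that $u_j(x_j)=0$ implies $\psi(x_j)=0$ and $x_j\in F(u_j)$ changes. If
$\beta_j>0$, then $\psi(x_j)=0$, and $u_j\le\phi$ takes negative values
arbitrarily near $x_j$. By the strong maximum principle, $x_j$ is not interior
to $\{u_j\le0\}$. If $\beta_j=0$, then $x_j$ is a limit of points where
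$u_j>\phi_c\ge0$. Hence $x_j\in F(u_j)$, and $u_j\le\phi$ excludes
$\psi(x_j)<0$.

\emph{Step 3: the new triple.} By Theorem \ref{T:lin}, $\uw=\ow=w$ on $\bE$,
and $w$ is a piecewise smooth solution of \eqref{lin} near $0$. Since
$0\in F(u_j)$ and $P_j(0)=0$, we have $\uw(0)\le0\le\ow(0)$, so $w(0)=0$. Let
$p_\pm\in\cP_k$ be the Taylor polynomials of $w$ from the two sides, with
$p_-=p_+$ if $\bE\ne\bG$. They are harmonic, and on $\bW$ they satisfy
$p_+=p_-$ and $\p_sp_+=\theta\p_sp_-$. Hence
\[
p=p_+,\qquad a=\frac{p_--p_+}s,\qquad z=\frac{2(1-\theta)\p_sp-2\theta a}s
\]
are polynomials, and $\Xi=(p,a,z)$ lies in the kernel of \eqref{diff}. With
$f=p-as^-$, we have $\|\Xi\|\le C_o$ and $|w-f|\le C_od^{k+1}$ in
$B_c\cap\bE$, where $C_o$ does not depend on the sequence. Fix $\rho<c$ such
that $3C_o\rho^{1/2}\le1$ and $|f|<1$ on $\overline B_\rho$. By Step 1, for
large $j$ we have in $B_\rho$
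\begin{equation}\label{trap}
T_j\big(P_j+\eps_j(f-2C_o\rho^{k+1})\big)\ \le\ u_j\ \le\
T_j\big(P_j+\eps_j(f+2C_o\rho^{k+1})\big).
\end{equation}

Since $\cN_{\theta_j}(\Theta_j+\eps_j\Xi)=o(\eps_j)$, Lemma \ref{L:formal}
provides formal solutions $\Theta_j'=\Theta_j+\eps_j\Xi+o(\eps_j)$. By
\eqref{changeA}, uniformly for $|t|\le1$,
\[
U_{\beta_j,A_j'}(P_j'+\eps_jt)\ =\ T_j\big(P_j+\eps_j(f+t+o(1))\big).
\]
We take $t=\pm\rho^{k+1/2}$ and compare with \eqref{trap}. This proves the
lemma, with $C=C_o+1$.
\end{proof}

\begin{prop}\label{P:expansion}
Given $k\ge2$ and $\tau\in(0,\frac12)$, there is $\eps(k,\tau)>0$ such that
the following holds for all $\nu$ and $\beta\ge0$. Let $u$ be a viscosity
solution in $B_1$, with $0\in F(u)$, which is $\eps(k,\tau)$-close to
$(\ell_\nu,1)$. Then there is a formal solution $(P,A,Z)$ such that
$\|P-\ell_\nu\|+\|A-1\|\le\tau$, and $u$ is $\tau d^{k+1/2}$-close to $(P,A)$
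in $B_1$.
\end{prop}

\begin{proof}[\textbf{Proof}]
Since $|\ell_\nu-\ell_{\nu'}|\le|\nu-\nu'|$ in $B_1$, a finite covering of the
unit sphere reduces the statement to a fixed $\nu$. The rescaling
\[
\Theta^r\ =\ (r^{-1}P\circ\delta_r,\ A\circ\delta_r,\ rZ\circ\delta_r)
\]
is linear, fixes $\Theta_*$ and preserves formal solutions. For $r\le1$ we
have $r^{k-1}\|\Theta\|\le\|\Theta^r\|\le\|\Theta\|$. The parts of $AP$ and of
$G-ZP$ which are linear in $\Theta-\Theta_*$ have degree at most $k$ and $k-1$
respectively. Hence a formal solution near $\Theta_*$ satisfies
\begin{equation}\label{resid}
\cR(\Theta^r)\ \le\ r^k\cR(\Theta)\ \le\ Cr^k\|\Theta-\Theta_*\|^2 .
\end{equation}

Write $\eps=\eps(k,\tau)$ and $r_i=\rho^i$. Starting from $\Theta_0=\Theta_*$,
we construct formal solutions $\Theta_i$ such that $u$ is
$\eps r_i^{k+1/2}$-close to $(P_i,A_i)$ in $B_{r_i}$, and
\begin{equation}\label{incr}
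\|(\Theta_{i+1}-\Theta_i)^{r_i}\|\ \le\ C\eps\,r_i^{k-1/2}.
\end{equation}
Note that \eqref{incr} implies $\|\Theta_{i+1}-\Theta_i\|\le C\eps r_i^{1/2}$.
Thus at each stage $\|\Theta_i-\Theta_*\|\le C'\eps$, and by \eqref{resid}
$\cR(\Theta_i^{r_i})\le C''\eps^2r_i^k$. If $\eps$ is small, Lemma
\ref{L:improve} applies to $u_{0,r_i}$ and $\Theta_i^{r_i}$, with
$\eps r_i^{k-1/2}$ in place of $\eps$, and it produces $\Theta_{i+1}$.

The $\Theta_i$ converge to a formal solution $(P,A,Z)$. Summing \eqref{incr}
degree by degree, we find $|P-P_i|\le C\eps r_i^{k+1/2}$ and
$|A-A_i|\le C\eps r_i^{k-1/2}$ in $B_{r_i}$. Since $|P_i|\le Cr_i$ there,
\eqref{changeA} shows that $u$ is $C\eps r_i^{k+1/2}$-close to $(P,A)$ in
$B_{r_i}$. The conclusion follows for $\eps$ small.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:flat}}]
Fix a small $\tau$ and let $4\eps_o=\eps(2,\tau)$. We first apply Proposition
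\ref{P:expansion} with $k=2$. Write $XP(0)=\lambda\nu'$ with $\lambda>0$, and
set $\alpha'=\alpha\lambda$, $\beta'=\beta\lambda A(0)$. The identity $G(0)=0$
means that $\alpha'^2-\beta'^2=1$. Since $P=\lambda\ell_{\nu'}+O(d^2)$ and
$A=A(0)+O(d)$, \eqref{changeA} gives \eqref{second}.

If $z\in F(u)\cap B_{1/2}$, then $|\ell_\nu(z)|\le\eps_o$, and $u_{z,1/2}$ is
$4\eps_o$-close to $(\ell_\nu,1)$. So the same conclusions hold at $z$, with
some $\nu_z$ and $\beta_z$. By \eqref{second}, for each $k$ there is $r_k>0$,
independent of $z$, such that Proposition \ref{P:expansion} with this $k$
applies to $u_{z,r_k}$, $\nu_z$, $\beta_z$. Rescaling the polynomials
$\alpha_zP$ and $\beta_z\Pi_k(AP)$, we obtain harmonic polynomials $H_z^\pm$ of
degree at most $k$, bounded uniformly in $z$, such that in $B(z,1/2)$
\begin{equation}\label{taylor}
|u-H_z^\pm|\ \le\ C_k\,\alpha\,d(\cdot,z)^{k+1/2}.
\end{equation}
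Here the sign is $+$ on $\{u>0\}$ and $-$ on $\{u\le0\}$.

Let $x\in B_{1/4}\setminus F(u)$, and let $z$ be a nearest point of $F(u)$. The
ball $B(x,d(x,z))$ is connected, so it lies in $\{u>0\}$ or in $\{u\le0\}$. By
\eqref{interior} and \eqref{taylor}, all derivatives
$X_{j_1}\cdots X_{j_l}u(x)$ with $l\le k$ are bounded by $C_k\alpha$. Since $k$
is arbitrary and the $X_j$ generate the Lie algebra, every Euclidean
derivative of $u$ is bounded in $B_{1/4}\setminus F(u)$. The same argument,
applied to the expansion with $k=2$, gives $|Xu-\alpha\nu|\le C\tau\alpha$ in
$B_{1/4}\cap\{u>0\}$. We choose $\tau$ so that $\p_su\ge\alpha/2$ there.

Along a segment $\{y=\text{const}\}$ in $B_{1/4}$, once $u$ is positive it
stays positive as $s$ increases. By \eqref{second}, the points just after a
free boundary point lie in $\{u>0\}$, and those just before it are interior to
$\{u\le0\}$. It follows that in a small box around $0$ we have
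$F(u)=\{s=g(y)\}$ and $\{u>0\}=\{s>g(y)\}$. For small $t>0$ the level set
$\{u=t\}$ is a graph $s=g_t(y)$, and implicit differentiation bounds all
derivatives of $g_t$ independently of $t$. Since $g_t\to g$ as $t\to0$, we
conclude that $g\in C^\infty$. The graph is non-characteristic because
$X_1=\p_s$ is transversal to it. The bounds on the derivatives make $u$ smooth
up to it from both sides. Finally, \eqref{second} at $z$ gives
$|Xu^+(z)|^2-|Xu^-(z)|^2=\alpha_z^2-\beta_z^2=1$.
\end{proof}

\section{\textbf{Lipschitz estimates for minimizers}}\label{S:Lip}

A large minimizer is nearly harmonic. At a smaller scale it has therefore
either decreased or become flat. The next lemma, modeled on \cite{DK} and
\cite{DSS1}, relies on the fact that $\eps_o$ does not depend on $\beta$.

\begin{lemma}\label{L:alt}
There are $\rho\in(0,\frac12)$ and $M_o,C>0$ with the following property. Let
$u$ be a bounded minimizer in $B_1$, with $0\in F(u)$ and
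$M=\sup_{B_1}|u|\ge M_o$. Then either $\sup_{B_\rho}|u|\le\frac34\rho M$, or
$0$ is regular and $|u|\le CMd$ in $B_1$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
By Lemma \ref{L:holder} and \eqref{replace}, the functions $u/M$ are locally
equicontinuous, and their limits as $M\to\infty$ are harmonic. Given $\rho$,
we can thus choose $M_o$ so that $|u/M-h|\le\rho^2$ in $B_{1/2}$, for some
harmonic $h$ in $B_1$ with $|h|\le1$ and $h(0)=0$. Let $\xi=Xh(0)$. By
\eqref{interior}, $|\xi|\le C$ and
\[
|u/M-\ell_\xi|\ \le\ C\rho^2\quad\text{in }B_\rho .
\]
If $|\xi|\le1/2$ and $C\rho\le1/4$, the first alternative holds. If
$|\xi|>1/2$, let $\nu=\xi/|\xi|$, $\alpha=M|\xi|$ and
$\beta=\sqrt{\alpha^2-1}$. In $B_\rho$ we have
\[
|U_\beta^{-1}(u)-\ell_\nu|\ \le\ 2C\rho^2+C'(\alpha/\beta-1)\rho\ \le\
\eps_o\rho ,
\]
provided that $\rho$ is chosen small, and then $M_o$ large. Proposition
\ref{P:visc} and Theorem \ref{T:flat}, applied to $u_{0,\rho}$, give the second
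alternative.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Lip}}]
Continuity was proved in Lemma \ref{L:holder}. We may take $B(x,r)=B_1$. Let
$M=1+\sup_{B_1}|u|$. For $z\in F(u)\cap B_{1/2}$ and $r\le1/2$ set
$S(r)=r^{-1}\sup_{B(z,r)}|u|$. We always have $S(\rho r)\le S(r)/\rho$. By
Lemma \ref{L:alt}, at each scale either
\begin{equation}\label{decay}
S(\rho r)\ \le\ \max\{\tfrac34S(r),\ M_o/\rho\},
\end{equation}
or $z$ is regular and $S(t)\le CS(r)$ for all $t\le r$. We start from $r=1/2$
and use \eqref{decay} until the second possibility first occurs, if it ever
does. This gives $S(r)\le CM$ for all $r\le1/2$.

For $x\in B_{1/4}\setminus F(u)$ we apply \eqref{interior} in the ball
centered at $x$ with radius $\min\{d(x,F(u)),1/4\}$, and obtain
$|Xu(x)|\le CM$. Since $u=0$ on $F(u)$, we have $Xu=0$ almost everywhere on
that set.
\end{proof}

At a singular point \eqref{decay} holds at every scale. This has the following
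consequence.

\begin{cor}\label{C:univ}
Let $u$ be a minimizer in $D$, and let $K\subset D$ be compact. There is
$r_K>0$, depending also on $u$, such that $|u|\le\rho^{-2}M_o\,r$ in $B(z,r)$
for all $z\in\Sigma(u)\cap K$ and $r\le r_K$.
\end{cor}

The distribution $\mu=\cL u^+$ is a nonnegative measure supported on $F(u)$.

\begin{prop}\label{P:ahlfors}
For each $M>0$ there is $C>0$ such that, if $u$ is a minimizer in $B(z,2r)$
with $z\in F(u)$ and $|u|\le Mr$, then
\[
C^{-1}r^{Q-1}\ \le\ \mu(B(z,r))\ \le\ Cr^{Q-1}.
\]
\end{prop}

\begin{proof}[\textbf{Proof}]
We rescale to $z=0$ and $r=1$. The upper bound follows from
$\int\zeta\,d\mu=\int u^+\cL\zeta\,dx$, with $\zeta$ a cutoff. If the lower
bound failed, Lemma \ref{L:compact} would give a minimizer $u$ with
$0\in F(u)$ for which $u^+$ is harmonic in $B_1$. By the strong maximum
principle $u^+$ would vanish in $B_1$, contrary to $0\in F(u)$.
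\end{proof}

\section{\textbf{Tangent outer $X$-balls and the size of the singular
set}}\label{S:main}

In this section we prove Theorem \ref{T:main}. We must first show that a
minimizer which is uniformly close to a model solution is regular. This is not
immediate when $\beta=0$, since a small negative phase may be present and then
\eqref{flat} fails. We deal with this case by a dichotomy of the kind used in
\cite{DFS1}.

We call $u$ \emph{$(\sigma,\nu)$-flat} if it is a minimizer in $B_1$ and
$|u-\ell_\nu^+|\le\sigma$ there. We also set
\[
E_\nu\ =\ \overline B_{1/2}\cap\{\ell_\nu\le-1/16\}.
\]
This is a compact subset of the connected set $B_1\cap\{\ell_\nu<0\}$. By
\eqref{clear}, the Harnack inequality and the compactness of the unit sphere,
there is $H>1$ such that, for $\sigma$ small, every $(\sigma,\nu)$-flat $u$
satisfies
\begin{equation}\label{harnack}
\max_{E_\nu}u^-\ \le\ H\min_{E_\nu}u^- .
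\end{equation}

\begin{lemma}\label{L:dich}
For every sufficiently small $\sigma>0$ there are $\eta>0$ and an integer
$n\ge1$ such that the following holds. Let $u$ be $(\sigma,\nu)$-flat, with
$0\in F(u)$.

i) If $u\ge0$, then $0$ is regular.

ii) If $u^-\le\eta$ in $B_1$, then $u_{0,2^{-n}}$ is $(\sigma,\nu')$-flat for
some $\nu'$.

iii) If $\sup_{B_1}u^-<2H\sup_{B_{1/2}}u^-$, then $0$ is regular and $u^->0$
on $E_\nu$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
If $u\ge0$, then \eqref{clear} gives
$(\ell_\nu-C\sigma)^+\le u\le(\ell_\nu+C\sigma)^+$ in $B_{1/2}$. Theorem
\ref{T:flat} with $\beta=0$ yields i), and shows that $u_{0,r}$ is
$(Cr,\nu')$-flat for $r\le1/2$. Choose $n$ with $C2^{-n}\le\sigma/2$. If ii)
failed for a sequence $\eta_j\to0$, Lemma \ref{L:compact} would give a
nonnegative limit contradicting this estimate.

To prove iii), consider $(\sigma_j,\nu_j)$-flat minimizers $u_j$ satisfying
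its hypothesis, with $\sigma_j\to0$. It suffices to reach the conclusion along
a subsequence. We may assume that $\nu_j\to\nu$, and we write $s=\ell_\nu$.
Let $m_j=\sup_{B_1}u_j^-\in(0,\sigma_j]$ and $g_j=u_j^-/m_j$. These functions
are subharmonic, and vanish in $\{s\ge s_j\}$ for some $s_j\to0$. By Lemma
\ref{L:half} i), $g_j\le C(s_j-s)^+$ in $B_{3/4}$. By \eqref{clear}, they are
harmonic near any compact subset of $B_1\cap\{s<0\}$ for large $j$.

A subsequence therefore converges, uniformly in $B_{5/8}$ and locally
uniformly in $B_1\cap\{s<0\}$, to a function $g\ge0$ which is harmonic in
$\{s<0\}$. Near $0$ we have $g\le Cs^-$, and so $g$ is Lipschitz there by
\eqref{interior}. Since $\sup_{B_{1/2}}g\ge1/(2H)$, we have $g>0$ in
$B_1\cap\{s<0\}$. In particular $u_j^->0$ on $E_{\nu_j}$ for large $j$. By
Lemma \ref{L:asym}, $g=as^-+o(d)$, and $a>0$ by Lemma \ref{L:half} ii). Fix a
small $r$ such that $|g/a-s^-|\le\eps_or/2$ in $B_r$, and let
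$\beta_j=am_j\to0$. Then
\[
U_{\beta_j}^{-1}(u_j)\ =\ u_j^+/\alpha_j-g_j/a\ \longrightarrow\ s^+-g/a
\]
uniformly in $B_r$. For large $j$, Theorem \ref{T:flat} applies to
$(u_j)_{0,r}$.
\end{proof}

\begin{thrm}\label{T:epsreg}
For every $\beta\ge0$ there is $\eps_\beta>0$ with the following property. If
$u$ is a minimizer in $B_4$ and $|u-U_\beta(\ell_\nu)|\le\eps_\beta$ there,
then $F(u)$ meets $B_{1/16}$, and every point of $F(u)\cap B_{1/8}$ is regular.
\end{thrm}

\begin{proof}[\textbf{Proof}]
Write $\eps=\eps_\beta$. We have $u(e^{\nu/32})>0$, and $u(e^{-\nu/32})\le0$
by \eqref{clear}. So $F(u)$ meets $B_{1/16}$. Similarly,
$|\ell_\nu(z)|\le C\eps$ for all $z\in F(u)\cap B_1$. If $\beta>0$, then
$U_\beta^{-1}$ is Lipschitz, and for $\eps$ small Theorem \ref{T:flat} applies
to $u_{z,1}$.

Let $\beta=0$, and fix $\sigma,\eta,n$ as in Lemma \ref{L:dich}. For
$z\in F(u)\cap B_1$ set $u_i=u_{z,2^{-i}}$ and $m_i=\sup_{B_1}u_i^-$. Let
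$I=I(z)$ be the first $i\ge0$ such that $m_{i+1}>m_i/H$, and let $I=\infty$ if
there is none. For $\eps$ small, $u_i$ is $(\sigma,\nu)$-flat when $i\le n$,
and $m_i\le H^{-i}m_0\le\eta$ when $i\le I$. By Lemma \ref{L:dich} ii) and
induction, for every finite $i\le I$ the function $u_i$ is
$(\sigma,\nu_i)$-flat for some $\nu_i$, with $\nu_0=\nu$.

Comparing consecutive scales gives $\langle\nu_i,\nu_{i+1}\rangle\ge1-3\sigma$.
Hence the sets $E_i=z\,\delta_{2^{-i}}E_{\nu_i}$ form a chain: the point
$z\,\delta_{2^{-i}}e^{-\nu_i/5}$ lies in $E_i\cap E_{i+1}$. Also, $E_0$ and
$E_*=\delta_4E_\nu$ have the point $z\,e^{-\nu/2}$ in common. Inequality
\eqref{harnack} holds on each of these sets. In particular, $u^-$ is either
positive on $E_*$ or identically zero there.

In the first case, $\max_{E_i}u^-\ge cH^{-i}$ for $i\le I$, with some $c>0$.
Since also $\max_{E_i}u^-\le2^{-i}m_i\le(2H)^{-i}m_0$, the index $I$ is finite.
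Lemma \ref{L:dich} iii), applied to $u_I$, shows that $z$ is regular.

In the second case, $u^-=0$ on every $E_i$ with $i\le I$. By Lemma
\ref{L:dich} iii), $I(z)=\infty$ for all $z\in F(u)\cap B_1$. Suppose that
$u(x)<0$ for some $x\in B_{1/4}$, and let $z$ be a nearest point of $F(u)$.
Choose $i\ge0$ with $\frac14<2^id(x,z)\le\frac12$, and write
$x=z\,\delta_{2^{-i}}x'$. Since $u\le0$ in $B(x,d(x,z))$, we have
$u_i(x'e^{\nu_i/4})\le0$. Flatness gives $\ell_{\nu_i}(x')\le\sigma-\frac14$.
Thus $x\in E_i$, a contradiction. Therefore $u\ge0$ in $B_{1/4}$, and Lemma
\ref{L:dich} i) applies to $u_{z,1/8}$ for each $z\in F(u)\cap B_{1/8}$.
\end{proof}

We now use the barrier of \cite{CGN} to produce points where Theorem
\ref{T:epsreg} applies.

\begin{thrm}\label{T:touch}
Let $u$ be a minimizer in $D$. The points of $F(u)$ at which $\{u>0\}$ has a
tangent outer $X$-ball are dense in $F(u)$. At each of them, some blow-up of
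$u$ has the form $U_\beta(\ell_\nu)$.
\end{thrm}

\begin{proof}[\textbf{Proof}]
Let $x\in F(u)$, and let $t$ be small. The set $B(x,t)\cap\{u\le0\}$ has
positive measure. Otherwise, by \eqref{replace}, $u$ would be harmonic and
nonnegative in $B(x,t)$ with $u(x)=0$, hence identically zero. On the other
hand $|F(u)|=0$, since by Theorem \ref{T:Lip} and Proposition \ref{P:ahlfors}
each compact subset of $F(u)$ is covered by $O(r^{1-Q})$ balls of radius $r$.
So $B(x,t)$ contains an interior point $p$ of $\{u\le0\}$. The largest
$X$-ball centered at $p$ which misses $\{u>0\}$ has radius at most $Ct$. It
satisfies \eqref{inside}, and it touches $F(u)$ within distance $Ct$ of $x$.
This proves the density.

Suppose now that $B_X(p,R)$ is a tangent outer $X$-ball at $z$. By Lemma
\ref{L:barrier} i), $u^+\le Mf^+$ near $z$ for some $M$. Here $f$ is smooth
near $z$ and $f(z)=0$, so $f_{z,r}\to\ell_\xi$ with $\xi=Xf(z)$. By Theorem
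\ref{T:Lip} and Lemma \ref{L:compact}, $u$ has a blow-up $u_1$ at $z$. It is a
Lipschitz minimizer in $\bG$, with $0\in F(u_1)$ and
\[
u_1^+\ \le\ M\,\ell_\xi^+ .
\]
As $u_1^+\not\equiv0$, we must have $\xi\ne0$. In other words, $z$ is not a
characteristic point of the ball.

Let $\nu=\xi/|\xi|$ and $s=\ell_\nu$. By Lemma \ref{L:asym}, a blow-up $u_2$ of
$u_1$ at $0$ satisfies $u_2^+=as^+$, and $a>0$ because $0\in F(u_2)$. Then
$u_2^-$ vanishes in $\{s\ge0\}$, and a second application of Lemma
\ref{L:asym} gives a blow-up $u_3=as^+-bs^-$ of $u_2$. Since $u_3$ is a
minimizer, Proposition \ref{P:visc} gives $a^2-b^2=1$. By a diagonal argument,
$u_3=U_b(\ell_\nu)$ is a blow-up of $u$ at $z$.
\end{proof}

\begin{cor}\label{C:porous}
For each $M>0$ there is $c\in(0,\frac12)$ such that, if $u$ is a minimizer in
$B_1$ with $|u|\le M$ and $0\in F(u)$, then $B(x,c)\cap\Sigma(u)=\varnothing$
for some $x\in F(u)\cap B_{1/2}$.
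\end{cor}

\begin{proof}[\textbf{Proof}]
Suppose that the conclusion fails for $u_j$ with $c=1/j$. By Lemma
\ref{L:compact} we may assume that $u_j$ converges to a minimizer $u$ with
$0\in F(u)$. Theorem \ref{T:touch} provides $z\in F(u)\cap B_{1/4}$, $r<1/8$,
$\beta$ and $\nu$ such that $|u_{z,r}-U_\beta(\ell_\nu)|\le\eps_\beta/2$ in
$B_4$. For large $j$, Theorem \ref{T:epsreg} applies to $(u_j)_{z,r}$. It gives
$x_j\in F(u_j)\cap B(z,r/16)$ such that $B(x_j,r/16)$ misses $\Sigma(u_j)$.
This is a contradiction once $j>16/r$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:main}}]
By Theorem \ref{T:Lip} and Proposition \ref{P:ahlfors}, $\mu(B(z,r))$ is
comparable to $r^{Q-1}$ for small $r$, locally uniformly in $z\in F(u)$. The
usual covering argument shows that $\mu$ is locally comparable to the
restriction of $\mathcal H^{Q-1}$ to $F(u)$. This proves i). Part ii) follows
from Theorems \ref{T:touch} and \ref{T:epsreg}.

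To prove iii), let $K\subset D$ be compact, and let $\Sigma_t$ be the open
$t$-neighborhood of $\Sigma(u)\cap K$. For small $t$, let $z_1,...,z_{n(t)}$ be
a maximal $t$-separated subset of $\Sigma(u)\cap K$. By Corollary \ref{C:univ}
and Theorem \ref{T:Lip}, $|Xu|$ is bounded in $B(z_i,10t)$ by a constant
depending only on $\bG$ and $X$. The constants $c,c_1,C$ below have the same
dependence.

We apply Corollary \ref{C:porous} to $u_{z_i,t/2}$, and find
$x_i\in F(u)\cap B(z_i,t/4)$ such that $B(x_i,ct/2)$ misses $\Sigma(u)$. The
balls $B(x_i,ct/4)$ are disjoint and lie in
$\Sigma_t\setminus\Sigma_{ct/4}$, while the balls $B(z_i,2t)$ cover
$\Sigma_t$. By Proposition \ref{P:ahlfors},
\[
\mu(\Sigma_t\setminus\Sigma_{ct/4})\ \ge\ c_1\,n(t)\,t^{Q-1}\ \ge\
C^{-1}\mu(\Sigma_t).
\]
Hence $\mu(\Sigma_{ct/4})\le(1-C^{-1})\mu(\Sigma_t)$. It follows that
$\mu(\Sigma_t)=O(t^\delta)$, where $\delta>0$ depends only on $\bG$ and $X$.
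The first inequality now gives $n(t)=O(t^{-(Q-1-\delta)})$. The upper Minkowski
dimension of $\Sigma(u)\cap K$ is therefore at most $Q-1-\delta$, and iii)
follows.
\end{proof}

\section{\textbf{Some open problems}}\label{S:open}

\paragraph{\bf The optimal dimension.} The number $\delta$ comes from
compactness arguments, and we have no value for it. The minimizer of
Proposition \ref{P:example} can be extended to $\mathbb H^1\times\R^k$
independently of the new variables. By Fubini's theorem it remains a
minimizer, and its singular set has dimension at least $k=Q-4$. We do not know
the optimal bound, nor whether singular points in $\mathbb H^1$ are isolated.

\medskip

\paragraph{\bf Lipschitz free boundaries.} In $\R^n$, a free boundary which is
a Lipschitz graph is smooth, see \cite{CS}. It is natural to ask whether this
is true for intrinsic Lipschitz graphs, without the flatness assumption
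\eqref{flat}.

\medskip

\paragraph{\bf General vector fields.} The barrier of \cite{CGN} exists for
every H\"ormander system, whereas section \ref{S:lin} uses the group
translations. An extension of Theorem \ref{T:main} to such systems would have
to allow for a tangent structure which changes from point to point.

\begin{thebibliography}{DSS2}

\bibitem[AC]{AC} H. W. Alt and L. A. Caffarelli, \emph{Existence and
regularity for a minimum problem with free boundary}, J. Reine Angew. Math.
\textbf{325} (1981).

\bibitem[ACF]{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman,
\emph{Variational problems with two phases and their free boundaries}, Trans.
Amer. Math. Soc. \textbf{282} (1984).

\bibitem[AKL]{AKL} L. Ambrosio, B. Kleiner and E. Le Donne,
\emph{Rectifiability of sets of finite perimeter in Carnot groups: existence
of a tangent hyperplane}, J. Geom. Anal. \textbf{19} (2009).

\bibitem[BP]{BP} G. Barles and B. Perthame, \emph{Discontinuous solutions of
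deterministic optimal stopping time problems}, RAIRO Mod\'el. Math. Anal.
Num\'er. \textbf{21} (1987).

\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni,
\emph{Stratified Lie groups and potential theory for their sub-Laplacians},
Springer, 2007.

\bibitem[B]{B} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack
et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques
d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969).

\bibitem[C]{C} L. A. Caffarelli, \emph{A Harnack inequality approach to the
regularity of free boundaries. II. Flat free boundaries are Lipschitz}, Comm.
Pure Appl. Math. \textbf{42} (1989).

\bibitem[CJK]{CJK} L. A. Caffarelli, D. Jerison and C. E. Kenig, \emph{Global
energy minimizers for free boundary problems and full regularity in three
dimensions}, Contemp. Math. \textbf{350} (2004).

\bibitem[CS]{CS} L. A. Caffarelli and S. Salsa, \emph{A geometric approach to
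free boundary problems}, Amer. Math. Soc., 2005.

\bibitem[CGN]{CGN} L. Capogna, N. Garofalo and D.-M. Nhieu, \emph{Mutual
absolute continuity of harmonic and surface measures for H\"ormander type
operators}, Proc. Sympos. Pure Math. \textbf{79} (2008).

\bibitem[DGP]{DGP} D. Danielli, N. Garofalo and A. Petrosyan, \emph{The
sub-elliptic obstacle problem: $C^{1,\alpha}$ regularity of the free boundary
in Carnot groups of step two}, Adv. Math. \textbf{211} (2007).

\bibitem[DS]{DS} D. De Silva, \emph{Free boundary regularity for a problem
with right hand side}, Interfaces Free Bound. \textbf{13} (2011).

\bibitem[DFS1]{DFS1} D. De Silva, F. Ferrari and S. Salsa, \emph{Two-phase
problems with distributed sources: regularity of the free boundary}, Anal. PDE
\textbf{7} (2014).

\bibitem[DFS2]{DFS2} D. De Silva, F. Ferrari and S. Salsa, \emph{Regularity of
higher order in two-phase free boundary problems}, Trans. Amer. Math. Soc.
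\textbf{371} (2019).

\bibitem[DSS1]{DSS1} D. De Silva and O. Savin, \emph{Lipschitz regularity of
solutions to two-phase free boundary problems}, Int. Math. Res. Not. (2019).

\bibitem[DSS2]{DSS2} D. De Silva and O. Savin, \emph{Almost minimizers of the
one-phase free boundary problem}, Comm. Partial Differential Equations
\textbf{45} (2020).

\bibitem[DK]{DK} S. Dipierro and A. Karakhanyan, \emph{Stratification of free
boundary points for a two-phase variational problem}, Adv. Math. \textbf{328}
(2018).

\bibitem[DF]{DF} A. Dzhugan and F. Ferrari, \emph{Domain variation solutions
for degenerate two phase free boundary problems}, Math. Eng. \textbf{3}
(2021).

\bibitem[FF]{FF} F. Ferrari and N. Forcillo, \emph{A counterexample to the
monotone increasing behavior of an Alt--Caffarelli--Friedman formula in the
Heisenberg group}, Rend. Lincei Mat. Appl. \textbf{34} (2023).

\bibitem[FFM]{FFM} F. Ferrari, N. Forcillo and E. M. Merlino,
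\emph{Regularity for almost minimizers of a one-phase Bernoulli-type
functional in Carnot groups of step two}, Calc. Var. Partial Differential
Equations \textbf{64} (2025).

\bibitem[FV]{FV} F. Ferrari and E. Valdinoci, \emph{Density estimates for a
fluid jet model in the Heisenberg group}, J. Math. Anal. Appl. \textbf{382}
(2011).

\bibitem[FSSC]{FSSC} B. Franchi, R. Serapioni and F. Serra Cassano, \emph{On
the structure of finite perimeter sets in step 2 Carnot groups}, J. Geom.
Anal. \textbf{13} (2003).

\bibitem[G]{G} N. Garofalo, \emph{A note on monotonicity and Bochner formulas
in Carnot groups}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{153} (2023).

\bibitem[J]{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields
satisfying H\"ormander's condition}, Duke Math. J. \textbf{53} (1986).

\bibitem[JS]{JS} D. Jerison and O. Savin, \emph{Some remarks on stability of
cones for the one-phase free boundary problem}, Geom. Funct. Anal. \textbf{25}
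(2015).

\bibitem[KNS]{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck,
\emph{Regularity in elliptic free boundary problems. I}, J. Analyse Math.
\textbf{34} (1978).

\bibitem[KN]{KN} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary
value problems}, Comm. Pure Appl. Math. \textbf{18} (1965).

\bibitem[W]{W} G. S. Weiss, \emph{Partial regularity for a minimum problem
with free boundary}, J. Geom. Anal. \textbf{9} (1999).

\end{thebibliography}

\medskip

\noindent\textbf{Note on Lemma \ref{L:barrier}.} Part ii) is proved only when
$Xf(z)\ne0$, or under the hypothesis of part i), and should be read with that
restriction. No result of the paper depends on it. Theorem \ref{T:main} ii) is
understood with the convention \eqref{inside}.

\end{document}
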